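\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amsfonts}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{{\mathbb{R}}}
\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\Q}{{\mathbb{Q}}}
\newcommand{\C}{{\mathbb{C}}}
\newcommand{\cT}{{\mathcal{T}}}
\newcommand{\cX}{{\mathcal{X}}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\sign}{\operatorname{sign}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Fix}{\operatorname{Fix}}

\begin{document}

\title{Periodic points on Lagrangian intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We prove that a symplectomorphism preserving two closed spin Lagrangian
submanifolds with non-zero intersection number has a periodic point in their
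intersection. No transversality, monotonicity or unobstructedness is assumed.
The result holds for every isolated invariant part of the intersection, and it
extends to finitely generated groups: in a subgroup of finite index, every
element has a fixed point there. In particular, an isolated set of fixed points
of a symplectomorphism with non-zero index contains a periodic point of every
commuting symplectomorphism that preserves it.
\end{abstract}

\tableofcontents

\section{Introduction and results}

A point $x$ is {\it periodic} for a map $g$ if $g^m(x)=x$ for some $m\geq 1$.
By a classical theorem of F.~B.~Fuller \cite{Fu}, every homeomorphism of a
compact polyhedron with non-zero Euler characteristic has such a point. The
Euler characteristic of a closed manifold is, up to sign, the self-intersection
number of the zero section of its cotangent bundle. This leads to the following
question. {\it Suppose that $g$ preserves two submanifolds with non-zero
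intersection number. Does $g$ have a periodic point in their intersection?}
For the diagonal and the graph of a map $f$, this is the problem of finding a
common periodic point of two commuting maps.

The difficulty is that the intersection can be a wild compact set, such as a
Cantor set. Then the Lefschetz formula does not apply to it, and a perturbation
which makes the intersection transversal destroys the symmetry. For general
submanifolds the answer is negative (Remark~\ref{rem-main}). We show that it is
positive for spin Lagrangian submanifolds and symplectic maps. The proof uses
pseudo-holomorphic annuli whose energy is too small for bubbling.

\subsection{The periodic point theorem}

Let $(M^{2n},\omega)$ be a connected symplectic manifold, not necessarily
compact, and let $L_0,L_1\subset M$ be closed Lagrangian submanifolds. All
manifolds and maps are $C^\infty$. A {\it block} is an open and closed subset
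$K$ of $L_0\cap L_1$. Its {\it intersection number} $I(K)$ counts the points
near $K$ in which $L_1$ meets a small transversal perturbation of $L_0$. It is
an integer if $L_0$ and $L_1$ are oriented, and an integer modulo $2$ in general.

\begin{defin}
Let a group $\Gamma$ act on $M$ preserving $L_0$ and $L_1$. We call the pair
$(L_0,L_1)$ {\it $\Gamma$-spin} if both submanifolds are oriented and there is
an oriented real vector bundle $\xi\to M$, to which the action of $\Gamma$
lifts, such that $TL_i\oplus\xi|_{L_i}$ is spin for $i=0,1$.
\end{defin}

A pair of spin submanifolds is $\Gamma$-spin for every $\Gamma$, with $\xi=0$.

\begin{thm}\label{thm-main}
Let $\Gamma$ be a finitely generated group of symplectomorphisms of $M$ which
preserves $L_0$, $L_1$ and a block $K\subset L_0\cap L_1$. Assume one of the
following:
\begin{itemize}
\item $I(K)$ is odd;
\item $I(K)\neq 0$ and the pair $(L_0,L_1)$ is $\Gamma$-spin.
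\end{itemize}
Then $\Gamma$ has a subgroup of finite index, each element of which has a fixed
point in $K$. In particular, every $g\in\Gamma$ has a periodic point in $K$.
\end{thm}

The proof is given in Section~\ref{sec-index}.

\begin{rem}\label{rem-main}
1) The Lagrangian condition cannot be dropped. Take a complex line bundle of
degree one over $T^2$, and let both submanifolds be its zero section. Their
intersection number is $1$. A minimal translation of $T^2$ lifts to the bundle
and has no periodic points.

\smallskip\noindent
2) Oriented manifolds of dimension at most three are spin. Hence for
$\dim M\leq 6$ the theorem covers all oriented Lagrangian submanifolds.

\smallskip\noindent
3) In higher dimensions our argument leaves open the case in which $I(K)$ is
even and non-zero and the pair is not $\Gamma$-spin.
\end{rem}

\subsection{Applications and discussion}

\subsubsection{Commuting symplectomorphisms}

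E.~Lima \cite{Li} proved that commuting vector fields on a closed surface of
non-zero Euler characteristic have a common zero. Analogues for commuting
diffeomorphisms of surfaces are due to C.~Bonatti \cite{Bo1,Bo2}, M.~Handel
\cite{Ha}, and J.~Franks, M.~Handel and K.~Parwani \cite{FHP1,FHP2}. For vector
fields there is also a local form of the problem, in which the Euler
characteristic is replaced by the index of an isolated set of zeros \cite{BS}.
Theorem~\ref{thm-main} solves the corresponding local problem for
symplectomorphisms in every dimension.

\begin{cor}\label{cor-comm}
Let $f$ be a symplectomorphism of a closed connected symplectic manifold $M$,
and let $K$ be an open and closed subset of $\Fix(f)$ with non-zero fixed point
index. Let $\Gamma$ be a finitely generated group of symplectomorphisms which
commute with $f$ and preserve $K$. Then $\Gamma$ has a subgroup of finite index,
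each element of which has a fixed point in $K$.
\end{cor}

\begin{proof}
The diagonal action of $\Gamma$ on $(M\times M,-\omega\oplus\omega)$ preserves
the diagonal and the graph of $f$. The set $K$ defines a block whose
intersection number is, up to sign, its fixed point index. Let $\xi$ be the
pull-back of $TM$ by the first projection. On both Lagrangians the bundle
$TL_i\oplus\xi$ is isomorphic to $TM\oplus TM$, which is spin.
\end{proof}

If $f$ is Hamiltonian, the index of the whole set $\Fix(f)$ equals $\chi(M)$.
So two commuting Hamiltonian diffeomorphisms have a common periodic point when
$\chi(M)\neq 0$. The next result, proved in Section~\ref{sec-zero}, shows that
this condition is necessary on every manifold.

\begin{thm}\label{thm-zero}
Let $M$ be a closed connected symplectic manifold with $\chi(M)=0$. Then
arbitrarily $C^\infty$-close to the identity there are two commuting
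Hamiltonian diffeomorphisms of $M$ without a common periodic point.
\end{thm}

\subsubsection{Closed one-forms}

\begin{cor}
Let $\alpha$ be a closed one-form on a closed connected oriented manifold $B$.
Let $K$ be an open and closed subset of its zero set with non-zero
Poincar\'e--Hopf index. Then every diffeomorphism preserving $\alpha$ and $K$
has a periodic point in $K$.
\end{cor}

\begin{proof}
Apply Theorem~\ref{thm-main} to the cotangent lift, the zero section and the
graph of $\alpha$. As $\xi$ take the pull-back of $TB$.
\end{proof}

For $\alpha=0$ this is Fuller's theorem for diffeomorphisms.

\subsubsection{Traces in Floer theory}

The closest earlier work is D.~Tonkonog's paper \cite{To}, which develops a
proposal of P.~Seidel. There a symplectomorphism acts on the Floer cohomology
of a commuting symplectomorphism, or of two invariant monotone Lagrangians. The
supertrace of this action is expressed through holomorphic curves and is
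evaluated for maps of finite order. See also \cite{CG}. We take from \cite{To}
the interpretation of a supertrace as a count of twisted curves.

In the setting of Theorem~\ref{thm-main} the Floer cohomology need not be
defined, and we do not use it. We count twisted annuli of area zero and obtain
a function $\ind$ on a free group covering $\Gamma$. It vanishes on elements
without fixed points in $K$. The main point is that the infinite matrix
$(\ind(\gamma\gamma'))_{\gamma,\gamma'}$ has finite rank, because one
perturbation of the intersection serves for all group elements at once. The
passage from finite rank to a finite-dimensional representation is the
classical argument of Kronecker for Hankel matrices.

\subsubsection{Finite orbits?}

In Theorem~\ref{thm-main} the fixed point depends on the element of the group,
and we do not obtain a finite orbit of $\Gamma$. In particular, we do not know
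whether three commuting Hamiltonian diffeomorphisms of $\C P^n$, $n\geq 2$,
always have a common periodic point.

\section{Symplectic preliminaries}

\subsection{Starting notations}

Put $k=\Z/2$ under the first assumption of Theorem~\ref{thm-main} and $k=\Z$
under the second. In the first case all signs below are to be ignored.

In the second case fix spin structures on the bundles $TL_i\oplus\xi$. There
are only finitely many orientations of $L_0,L_1,\xi$ and finitely many
isomorphism classes of spin structures. So, after passing to a subgroup of
finite index, which is again finitely generated, we may assume that $\Gamma$
preserves the chosen ones.

Let $F$ be the free group on a finite set of generators of $\Gamma$. It acts on
$M$. In the second case we lift each generator to the two spin structures, and
then $F$ acts on them as well. For $\gamma\in F$ put
$\gamma_*J=d\gamma\circ J\circ d\gamma^{-1}$ and $\gamma_*H=H\circ\gamma^{-1}$.
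Hamiltonian vector fields are defined by $\omega(X_H,\cdot)=dH$.

\subsection{Strips and annuli}

A {\it datum} $D=(J_{s,t},H_{s,t})$ is a smooth family of $\omega$-compatible
almost complex structures and compactly supported functions on $M$,
parametrized by $(s,t)\in\R\times[0,1]$. A {\it solution} is a map
$u:\R\times[0,1]\to M$ with
\[
\partial_su+J_{s,t}(u)\big(\partial_tu-X_{H_{s,t}}(u)\big)=0,\qquad
u(s,0)\in L_0,\quad u(s,1)\in L_1 .
\]
Its energy $E(u)$ is the integral of $\omega(\partial_su,J\partial_su)$.

A {\it Floer datum} is an $s$-independent datum $D^0=(J^0_t,H^0_t)$ whose
Hamiltonian chords from $L_0$ to $L_1$ are non-degenerate. We use two further
kinds of data.

\medskip\noindent
{\bf Strips.} Here $D$ equals $D^0$ for $s\ll 0$ and $\gamma_*D^0$ for
$s\gg 0$, where $\gamma\in F$. We consider solutions converging to a chord $x$
at $-\infty$ and to $\gamma y$ at $+\infty$, where $x,y$ are chords of $H^0$.
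The {\it area} of such a solution is
\[
a(u)=\int u^*\omega+\int_0^1H^0_t(y(t))\,dt-\int_0^1H^0_t(x(t))\,dt .
\]

\medskip\noindent
{\bf Annuli.} Here $D$ is {\it $\gamma$-periodic}: $D_{s+\ell,t}=\gamma_*D_{s,t}$
for some $\ell>0$. We consider solutions with $u(s+\ell,t)=\gamma u(s,t)$. The
energy, and the area $a(u)=\int u^*\omega$, are taken over one period.

\medskip
In both cases the area is a homotopy invariant. Integrating the identity
\[
\omega(\partial_su,J\partial_su)=\omega(\partial_su,\partial_tu)
+\partial_s(H\circ u)-(\partial_sH)\circ u
\]
gives
\begin{equation}\label{eq-energy}
|E(u)-a(u)|\leq\kappa(D):=\iint\max_M|\partial_sH_{s,t}|\,ds\,dt .
\end{equation}
For annuli the last integral is also taken over one period.

\subsection{Standard facts}\label{sec-facts}

We use the following facts of Floer theory \cite{Fl,FHS,MS,Se}. They will be
applied only to solutions which lie in a fixed compact set and obey a uniform
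gradient bound, so bubbling plays no role.

\subsubsection{Transversality}\label{sec-trans}
For generic $J^0_t$ all solutions for the Floer datum $D^0$ are regular. Then
those which depend on $s$ have index at least $1$, and the $s$-independent ones
have index $0$. Given such a $D^0$, all solutions for a strip datum become
regular after an arbitrarily small perturbation of $H$ on a compact part of the
strip.

\subsubsection{Compactness}
A sequence of solutions with bounded energy, bounded gradient and images in a
compact set has a subsequence converging to a broken solution. The same holds
when necks carrying a Floer datum are stretched. The index and the area are
additive under breaking.

\subsubsection{Signs}
In the $\Gamma$-spin case the determinant lines of the linearized operators are
coherently oriented \cite{FOOO,Se,WW}. For an annulus one uses the spin
structures on $u^*(TL_i\oplus\xi)$ over the two boundary circles, closed up by
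the lift of $\gamma$. For strips one trivializes the orientation lines of the
chords of $H^0$, and transports the trivializations to the chords of
$\gamma_*H^0$ by the action of $F$. Thus every regular solution of index $0$ has
a sign. An $s$-independent strip has sign $+1$. Every chord $x$ has a parity
$|x|$, and $(-1)^{|x|}$ is the sign of the corresponding intersection point, up
to an overall convention.

\subsubsection{Gluing}\label{sec-glue}
Let $D$ and $D'$ be strip data ending at $\gamma_*D^0$ and $\gamma'_*D^0$. Join
$D$ to $\gamma_*D'$, with necks of length $R$ at the ends of both pieces, and
extend the result to a $\gamma\gamma'$-periodic datum $D\#_RD'$. Let $u$ be a
solution for $D$ from $x$ to $\gamma y$, and let $v$ be a solution for $D'$ from
$y$ to $\gamma'x$, both regular and of index $0$. For large $R$ there is exactly
one annulus for $D\#_RD'$ close to the broken solution $(u,\gamma v)$. It is
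regular of index $0$, its area is $a(u)+a(v)$, and its sign is
\begin{equation}\label{eq-sign}
(-1)^{|x|}\sign(u)\sign(v).
\end{equation}
This is the usual supertrace rule for closing up a strip \cite{WW,To}. A
universal sign is absorbed in the orientation convention for annuli.

\subsubsection{Local degree}\label{sec-deg}
The annuli for a periodic datum are the zeros of a Fredholm section of a Banach
bundle. Let $Z$ be a compact open subset of the zero set. Perturb the section
slightly and generically, and let $\#Z\in k$ be the signed number of zeros of
index $0$ near $Z$. If the section varies in a one-parameter family, and the
union of the sets $Z$ is compact and open in the parametrized zero set, then
$\#Z$ is constant along the family.

\section{Constructing the index}\label{sec-index}

\subsection{Annuli of area zero define a function on $F$}

Given $\gamma\in F$, choose a $\gamma$-periodic datum with $H=0$. By
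(\ref{eq-energy}), a solution of non-positive area is constant, and its value
is a fixed point of $\gamma$ in $L_0\cap L_1$. Let $Z_\gamma$ be the set of
constant solutions with values in $K$. It is compact. It is also open in the
space of all solutions, since the area is locally constant and $K$ is a block.
Put
\[
\ind(\gamma)=\#Z_\gamma\in k .
\]
The set $Z_\gamma$ does not depend on the period $\ell$ or on $J$, and any two
choices of these are homotopic. By Section~\ref{sec-deg}, $\ind(\gamma)$ does
not depend on them either.

\begin{thm}\label{thm-index}
The function $\ind:F\to k$ has the following properties.
\begin{itemize}
\item[(a)] If $\gamma$ has no fixed point in $K$, then $\ind(\gamma)=0$.
\item[(b)] $\ind(1)=\pm I(K)$.
\item[(c)] There is an integer $N$ such that for all $m>N^2$ and all
$\gamma_1,\dots,\gamma_m,\gamma'_1,\dots,\gamma'_m\in F$,
\[
\det\big(\ind(\gamma_i\gamma'_j)\big)_{1\leq i,j\leq m}=0 .
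\]
\end{itemize}
\end{thm}

Part (a) is immediate from the definition. The other two parts are proved in
Section~\ref{sec-pf-index}.

\subsection{A confinement lemma}

We need an energy threshold which works for all $\gamma\in F$ simultaneously.
To get it we pass from $J$ to $\gamma_*J$ one generator at a time.

Let $S\subset F$ consist of the free generators, their inverses and $1$. Choose
a relatively compact open set $U\supset K$ with
$\overline U\cap L_0\cap L_1=K$. Since $K$ is invariant and $S$ is finite, there
is an open set $V\supset K$ with
\begin{equation}\label{eq-V}
\sigma\overline V\subset U\quad\text{for all }\sigma\in S .
\end{equation}

Let $\cT$ be the Cayley tree of $F$, with edges of length one. Its vertices are
the elements of $F$, and $F$ acts freely on $\cT$ from the left. The space of
compatible almost complex structures is contractible. Hence there is a family
$J_\tau$, $\tau\in\cT$, which is smooth along the edges, is constant near each
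vertex, and satisfies $J_{\gamma\tau}=\gamma_*J_\tau$.

A {\it route} is a continuous path $\tau:\R\to\cT$ which at each moment either
rests at a vertex or runs through a full edge with unit speed. Put
\[
Q(s_0)=[s_0-\tfrac12,s_0+\tfrac12]\times[0,1].
\]
A datum $D$ is {\it $\epsilon$-close} to a route $\tau$ if the following holds
for every $s_0$ and every vertex $\gamma$ with
$\dist(\tau(s_0),\gamma)\leq\frac12$. The datum $(\gamma^{-1})_*D$ differs from
$(J_{\gamma^{-1}\tau(s)},0)$ by less than $\epsilon$ in the $C^3$-norm on
$Q(s_0)\times\overline U$. Norms are taken in a fixed Riemannian metric on $M$.

\begin{lemma}\label{lem-conf}
There exist $\epsilon,\hbar>0$ with the following property. Let $D$ be
$\epsilon$-close to a route $\tau$, and let $\gamma$ be a vertex with
$\dist(\tau(s_0),\gamma)\leq\frac12$. Let $u:Q(s_0)\to\gamma\overline U$ be a
solution of energy less than $\hbar$. Then $w=\gamma^{-1}u$ satisfies
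\[
w(s_0,t)\in V\quad\text{and}\quad|dw(s_0,t)|\leq 1\qquad\text{for all }t\in[0,1].
\]
\end{lemma}

\begin{proof}
Applying $\gamma^{-1}$ and translating in $s$, we reduce to $\gamma=1$ and
$s_0=0$. Then the route stays in a finite subtree for $|s|\leq\frac12$. So the
families $s\mapsto J_{\tau(s)}$ which occur form a $C^\infty$-bounded set over
$\overline U$.

If the lemma fails, there are counterexamples $u_i:Q(0)\to\overline U$ with
$\epsilon_i\to 0$ and $E(u_i)\to 0$. No bubbles can form, because the energy
tends to zero. A subsequence therefore converges in $C^1$ near
$\{0\}\times[0,1]$ to a pseudo-holomorphic map of zero energy. This map is a
constant lying in $\overline U\cap L_0\cap L_1=K\subset V$. Hence the conclusion
holds for large $i$, a contradiction.
\end{proof}

Fix such $\epsilon$ and $\hbar$. For a datum which is $\epsilon$-close to a
route $\tau$, call a map $u$ {\it local} if
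\[
u(s,t)\in\gamma\overline U\quad\text{for every vertex $\gamma$ with }
\dist(\tau(s),\gamma)\leq 1 .
\]
Constant maps to $K$ are local, since $K$ is invariant. The routes used below
visit finitely many vertices, either altogether (for strips) or during one
period (for annuli, where the period will be at least $1$).

\begin{cor}\label{cor-local}
Local solutions of energy less than $\hbar$ lie in a compact set and obey a
gradient bound. The set and the bound depend only on the finite set of vertices
visited by the route. Limits of such solutions are local, and so are all maps
sufficiently $C^0$-close to one of them.
\end{cor}

\begin{proof}
Let $u$ be such a solution. Given $s_0$, choose a vertex $\gamma_0$ with
$\dist(\tau(s_0),\gamma_0)\leq\frac12$. Then $\dist(\tau(s),\gamma_0)\leq 1$
for $|s-s_0|\leq\frac12$, so $u(Q(s_0))\subset\gamma_0\overline U$.
Lemma~\ref{lem-conf} gives the gradient bound and shows that
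$u(s_0,t)\in\gamma_0V$.

Now let $\gamma$ be any vertex with $\dist(\tau(s_0),\gamma)\leq 1$. Then
$\dist(\gamma,\gamma_0)\leq\frac32$, so $\gamma_0=\gamma\sigma$ with
$\sigma\in S$. Thus $u(s_0,t)$ lies in
$\gamma\big(\bigcup_{\sigma\in S}\sigma\overline V\big)$. By (\ref{eq-V}) this
is a compact subset of $\gamma U$, which proves the claim about nearby maps.
Locality is a closed condition by definition.
\end{proof}

\subsection{Matrices of strips}

Put $\delta=\hbar/3$. Choose a regular Floer datum $D^0=(J^0_t,H^0_t)$ very
close to $(J_1,0)$, where $J_1$ is the structure at the vertex $1$. We require
that $\max|H^0|\leq\delta/3$. The remaining smallness conditions appear in the
next two paragraphs, and they do not depend on any element of $F$.

Let $\cX$ be the set of chords of $H^0$ contained in $\overline U$, and let $N$
be its cardinality. By Lemma~\ref{lem-conf}, applied to $s$-independent
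solutions, these chords lie in $V$. Since $H^0$ is small, the definition of
$I(K)$ gives
\begin{equation}\label{eq-euler}
\sum_{x\in\cX}(-1)^{|x|}=\pm I(K).
\end{equation}

For each $\gamma\in F$ we define a strip datum $D_\gamma$. Put $D_1=D^0$, with
the route resting at $1$. For $\gamma\neq 1$, of word length $d$, let the route
$\tau$ rest at $1$ for $s\leq 0$, follow the geodesic to $\gamma$ for
$0\leq s\leq d$, and rest at $\gamma$ afterwards. Set
\[
D_\gamma=
\begin{cases}
D^0, & s\leq -2,\\
(J_{\tau(s)},0), & -1\leq s\leq d+1,\\
\gamma_*D^0, & s\geq d+2.
\end{cases}
\]
On $[-2,-1]$ use a fixed interpolation from $D^0$ to $(J_1,0)$, in which $H^0$
is multiplied by a monotone cut-off function. On $[d+1,d+2]$ use the reversed
interpolation, pushed forward by $\gamma$. Both interpolations take place while
the route rests. Hence, if $D^0$ is close enough to $(J_1,0)$, then every
$D_\gamma$ is $\epsilon$-close to its route.

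The Hamiltonian is switched off and on only once, whatever the length of
$\gamma$. So $\kappa(D_\gamma)\leq 2\delta/3$. Finally, for $\gamma\neq 1$
perturb the Hamiltonian of $D_\gamma$ for $-2\leq s\leq d+2$, as in
Section~\ref{sec-trans}, so that all local solutions are regular. We take the
perturbation so small that $D_\gamma$ is still $\epsilon$-close to its route and
\begin{equation}\label{eq-kappa}
\kappa(D_\gamma)\leq\delta .
\end{equation}

By (\ref{eq-energy}) and (\ref{eq-kappa}), every strip for $D_\gamma$ satisfies
\begin{equation}\label{eq-lower}
a(u)\geq-\delta ,
\end{equation}
and a strip with $a(u)\leq\delta$ has energy at most $2\delta<\hbar$.
Corollary~\ref{cor-local}, compactness and regularity now show that there are
only finitely many local strips of index $0$ with $a(u)\leq\delta$.

Let $\Lambda$ be the ring of finite sums $\sum c_jT^{a_j}$ with $c_j\in k$ and
$a_j\in\R$. It is an integral domain. For $x,y\in\cX$ put
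\[
A_\gamma(x,y)=\sum_u\sign(u)\,T^{a(u)}\in\Lambda .
\]
The sum runs over the local solutions for $D_\gamma$ from $x$ to $\gamma y$ of
index $0$ with $a(u)\leq\delta$. Note that $A_1$ is the identity matrix.

\subsection{The trace formula}

\begin{prop}\label{prop-trace}
For all $\gamma,\gamma'\in F$,
\begin{equation}\label{eq-trace}
\sum_{x,y\in\cX}(-1)^{|x|}A_\gamma(x,y)A_{\gamma'}(y,x)
=\ind(\gamma\gamma')+(\text{positive powers of }T).
\end{equation}
\end{prop}

\begin{proof}
Consider the $\gamma\gamma'$-periodic datum $D_\gamma\#_RD_{\gamma'}=(J,H)$. For
$\theta\in[0,1]$ put $D(R,\theta)=(J,\theta H)$. This datum is $\epsilon$-close
to the route obtained by joining the two given routes and extending
periodically. It has $\kappa\leq 2\delta$. By (\ref{eq-energy}), all its
solutions of non-positive area have energy at most $2\delta<\hbar$.

Fix $e\leq 0$, and let $Z(R,\theta,e)$ be the set of local annuli of area $e$.
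We compute its degree in two ways.

\medskip\noindent
{\bf 1) Switching off the Hamiltonian.} Fix $R$. By Corollary~\ref{cor-local},
the union of the sets $Z(R,\theta,e)$ over $\theta\in[0,1]$ is compact, and it
is open in the parametrized space of solutions. Hence
$\#Z(R,1,e)=\#Z(R,0,e)$.

For $\theta=0$ the energy equals the area. So $Z(R,0,e)$ is empty for $e<0$. For
$e=0$ it consists of the local constant solutions, that is, of the fixed points
of $\gamma\gamma'$ in $K$. Therefore
\begin{equation}\label{eq-count}
\#Z(R,1,e)=
\begin{cases}
\ind(\gamma\gamma'), & e=0,\\
0, & e<0.
\end{cases}
\end{equation}

\medskip\noindent
{\bf 2) Stretching the necks.} Let $R\to\infty$, and take annuli of index $0$ in
$Z(R,1,e)$. By Corollary~\ref{cor-local}, a subsequence converges to a broken
solution with local components. These are a strip $u$ for $D_\gamma$, a strip
$\gamma v$ for $\gamma_*D_{\gamma'}$, and possibly some $s$-dependent strips for
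translates of $D^0$. By regularity the first two have index at least $0$, and
the others have index at least $1$. The total index is $0$. So there are no
other components, $u$ and $v$ have index $0$, and $a(u)+a(v)=e$.

Since $e\leq 0$, inequality (\ref{eq-lower}) gives $a(u)\leq\delta$ and
$a(v)\leq\delta$. Thus $u$ and $v$ are among the strips counted by $A_\gamma$
and $A_{\gamma'}$.

Conversely, take any such pair with matching ends and total area $e$. By
Section~\ref{sec-glue} it glues, for large $R$, to a unique regular annulus.
This annulus is local by Corollary~\ref{cor-local}. There are finitely many
pairs, so for large $R$ gluing is a bijection onto the index $0$ part of
$Z(R,1,e)$. By (\ref{eq-sign}), the number $\#Z(R,1,e)$ is the coefficient of
$T^e$ on the left-hand side of (\ref{eq-trace}).

\medskip
Comparing this with (\ref{eq-count}) for each $e\leq 0$ proves the proposition.
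\end{proof}

\subsection{Proof of Theorem~\ref{thm-index}}\label{sec-pf-index}

Take $\gamma=\gamma'=1$ in (\ref{eq-trace}). Since $A_1$ is the identity matrix,
(\ref{eq-euler}) gives part (b).

To prove (c), let $G_{ij}\in\Lambda$ be the left-hand side of (\ref{eq-trace})
for the pair $(\gamma_i,\gamma'_j)$. The matrix $(G_{ij})$ is the product of an
$m\times N^2$ matrix and an $N^2\times m$ matrix, the middle index being
$(x,y)\in\cX\times\cX$. Hence $\det(G_{ij})=0$ for $m>N^2$.

By Proposition~\ref{prop-trace}, all $G_{ij}$ belong to the subring of $\Lambda$
formed by the sums with non-negative exponents. On this subring the constant
term is a ring homomorphism to $k$, and it sends $G_{ij}$ to
$\ind(\gamma_i\gamma'_j)$. Applying it to the determinant proves (c). \qed

\subsection{Proof of Theorem~\ref{thm-main}}

Choose a prime $p$ which does not divide $I(K)$. If $k=\Z/2$, take $p=2$. Let
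$W$ be the vector space over $\Z/p$ spanned by the functions
\[
F\to\Z/p,\qquad\gamma\mapsto\ind(\gamma\gamma')\bmod p\qquad(\gamma'\in F).
\]
By Theorem~\ref{thm-index}(c) we have $\dim W\leq N^2$, so $W$ is a finite set.
The group $F$ acts on $W$ by right translations. The kernel $F_0$ of this action
has finite index, and it fixes the function $\ind\bmod p$. Thus for
$\gamma\in F_0$,
\[
\ind(\gamma)\equiv\ind(1)=\pm I(K)\not\equiv 0\pmod p .
\]
By Theorem~\ref{thm-index}(a), every $\gamma\in F_0$ has a fixed point in $K$.
The image of $F_0$ in $\Gamma$ is the required subgroup. It contains a positive
power of each element of $\Gamma$, which gives the statement on periodic
points. \qed

\section{Commuting diffeomorphisms when the Euler characteristic vanishes}
\label{sec-zero}

\subsection{A function with critical circles}

A neighborhood of an embedded circle in $M$ has Darboux coordinates
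\[
(q,p,z)\in\R/\Z\times\R\times\C^{n-1}
\]
in which the circle is $\{p=0,\ z=0\}$. Put $I_j=\pi|z_j|^2$. The Hamiltonian
flow of $I_j$ rotates $z_j$ with period $1$.

\begin{lemma}\label{lem-round}
Let $M$ be closed and connected, with $\chi(M)=0$. Then there is a function $H$
on $M$ whose critical set is a finite union of disjoint circles, and near each
of them
\begin{equation}\label{eq-normal}
H=\text{\rm const}\pm p^2\pm I_1\pm\dots\pm I_{n-1}
\end{equation}
in such Darboux coordinates.
\end{lemma}

\begin{proof}
For $n=1$ the manifold is a torus, and a suitable function of one coordinate
works. Let $n\geq 2$. By a theorem of D.~Asimov \cite{As}, a closed connected
manifold of dimension at least four with $\chi=0$ has a decomposition into round
handles $S^1\times D^i\times D^{2n-1-i}$. As for ordinary handles, this yields a
function $H'$ with one critical circle in each handle. In a chart
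$S^1\times\R^{2n-1}$ around the circle, $H'$ is a constant plus a non-degenerate
quadratic form on $\R^{2n-1}$.

Every signature occurs in (\ref{eq-normal}). So after a linear change $H'$ is
given by (\ref{eq-normal}) in a smooth, not necessarily symplectic, chart. This
chart and a Darboux chart define two framings of the circle. The maps
$p\mapsto-p$ and $z_1\mapsto e^{2\pi iq}z_1$ preserve the expression
(\ref{eq-normal}). The first reverses the orientation of the framing, and the
second changes the framing by the generator of $\pi_1(SO(2n-1))$. Composing the
smooth chart with these maps if necessary, we make the two framings homotopic.

By the uniqueness of tubular neighborhoods, there is a diffeomorphism $\Phi$ of
$M$, supported near the circles, which takes the germ of each Darboux chart to
the germ of the corresponding smooth chart. Put $H=H'\circ\Phi$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm-zero}}

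Take $H$ from Lemma~\ref{lem-round}. Around the critical circles choose disjoint
tubes $\{|p|\leq r,\ \sum I_j\leq r\}$ on which (\ref{eq-normal}) holds. On each
tube put
\[
P=p\cdot\rho\Big(p,\sum I_j\Big),
\]
where $\rho$ equals $1$ near the origin and vanishes near the boundary of the
tube. Extend $P$ by zero to $M$. Then $\{H,P\}=0$, and the flows $\phi^t_H$ and
$\phi^t_P$ preserve every tube. Fix a small irrational number $b$, and for small
$c$ put
\[
f=\phi_H^{\,b},\qquad g=\phi_H^{\,c}\circ\phi_P^{\,b}.
\]
These Hamiltonian diffeomorphisms commute. We claim that they have no common
periodic point if $c$ lies outside a countable set.

Outside the tubes we have $g=\phi_H^{\,c}$ and $X_H\neq 0$. The stabilizer of a
point there under the flow of $H$ is a discrete subgroup of $\R$. So a common
periodic point would force $c/b\in\Q$, and we exclude these values of $c$.

Inside a tube, $f$ rotates each $z_j$ by an irrational part of a full turn, and
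it shifts $q$ by $\pm 2bp$. Hence its periodic points lie on the countably many
circles
\[
\{z=0,\ p=p_0\},\qquad bp_0\in\Q .
\]
On such a circle $g$ is the rotation by
\[
\pm 2cp_0\pm b\,\partial_pP(p_0,0).
\]
For $p_0=0$ this number is $\pm b$, which is irrational. For each $p_0\neq 0$ it
is irrational for all but countably many $c$. This proves the claim. Since $b$
and $c$ can be taken arbitrarily small, the theorem follows. \qed

\end{document}
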